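\documentclass[reqno,12pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\BF}{\mathbb F}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BO}{\mathbb O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\ScE}{\mathscr E}
\newcommand{\TB}{\widetilde{\mathcal B}}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\SSu}{\mathrm{SS}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
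\DeclareMathOperator{\rk}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title[Invariants of Arbitrary Subgroups]{$H(\BF_q)$-Invariants in Irreducible Representations of $G(\BF_q)$ for an Arbitrary Subgroup $H$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20C33, Secondary 20G05, 17B08, 14F20}
\keywords{Finite groups of Lie type, Distinguished Representations, Wave Front Sets, Singular Supports}

\begin{document}
\begin{abstract}
Let $H$ be any connected algebraic subgroup of a reductive group $G$. For a nilpotent orbit $\BO$, let $\frac12\dim\BO+\delta$ be the dimension swept out by the $H$-stable conic Lagrangian subvarieties of $\BO$. We prove that, in large characteristic, an irreducible representation of $G(\BF_q)$ with wave front set $\BO$ has $O(q^\delta)$ linearly independent $H(\BF_q)$-invariants. After a field extension of bounded degree, this order is attained in every family of unipotent representations. In particular, a family contains a distinguished representation over some extension if and only if $H$ preserves a conic Lagrangian in its orbit. We also obtain the sharp exponent in every Lusztig series.
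\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\BF_q$ and let $H$ be a closed connected subgroup. Harmonic analysis on $G(\BF_q)/H(\BF_q)$ starts from the numbers $\dim\rho^{H(\BF_q)}$, where $\rho$ runs through the irreducible representations of $G(\BF_q)$. One calls $\rho$ \emph{distinguished} if this number is not zero.

Most of what is known concerns symmetric subgroups. Lusztig \cite{Lu90} computed the multiplicities of the Deligne--Lusztig virtual representations. Irreducible representations were treated by Lusztig \cite{Lu00} for Galois pairs and by Henderson \cite{He03} for $\GL_n$, and Zhang \cite{Zh13} listed the distinguished unipotent representations for the pair $(\Sp_{4n}(\BF_q),\Sp_{2n}(\BF_{q^2}))$. Dagan \cite{Da26} has recently found necessary conditions valid for all involutions. For spherical subgroups the multiplicities are bounded, by Aizenbud and Avni \cite{AA} and Shechter \cite{She}. For other subgroups they grow with $q$. This growth was studied by Reeder \cite{Re07} for Deligne--Lusztig characters and reductive $H$, and by Letellier \cite{Le13} for tensor products of unipotent characters of $\GL_n$. Asymptotic formulas for virtual representations say little about their small constituents, because the leading terms cancel.

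Zhang's list is indexed by special symbols, that is, by Lusztig families. This suggests two questions for an arbitrary $H$: which families contain distinguished representations, and how large are the multiplicities in each family? The aim of this paper is to answer both.

Let $R\subset\BC$ be a finitely generated ring. Let $G$ be a connected reductive group over $R$, and $H$ a smooth closed subgroup with connected fibres. The same letters denote the complex groups, and $\Fh^\perp\subset\Fg^*$ is the annihilator of the Lie algebra of $H$. An \emph{$R$-field} is a finite field $k$ with a homomorphism $R\to k$. In large characteristic, each irreducible representation of $G(k)$ has a \emph{wave front set} \cite{Lu92}, which we view as a complex nilpotent orbit $\BO\subset\Fg^*$. The wave front sets of unipotent representations are special, and two unipotent representations lie in the same family exactly when they have the same wave front set.

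The orbit $\BO$ is a symplectic variety, stable under scaling. Define
$$
\BO_H=\text{the closure in $\BO$ of the union of its $H$-stable conic Lagrangians.}
$$
Here a Lagrangian is a closed irreducible algebraic subvariety, possibly singular. A conic Lagrangian is $H$-stable if and only if it lies in $\Fh^\perp$, so $\BO_H\subset\BO\cap\Fh^\perp$. We put $\dim\emptyset=-\infty$ and $q^{-\infty}=0$.

\begin{thm}\label{thm:main}
There are a nonzero $r\in R$ and positive integers $C,m$ with the following properties. Let $k$ be an $R[1/r]$-field, let $\BO$ be a nilpotent orbit, and put $\delta=\dim\BO_H-\frac12\dim\BO$.
\begin{enumerate}
\item Every irreducible representation $\rho$ of $G(k)$ with wave front set $\BO$ satisfies
$$\dim\rho^{H(k)}\le C\,|k|^{\delta}.$$
\item Let $\BO$ be special and let $k'/k$ have degree divisible by $m$. Then some unipotent representation $\rho$ of $G(k')$ with wave front set $\BO$ satisfies
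$$\dim\rho^{H(k')}\ge C^{-1}|k'|^{\delta}.$$
\item If $H$ is reductive, $\BO_H$ is the largest coisotropic subvariety of $\BO$ contained in $\Fh^\perp$. If $\BO$ is a Richardson orbit, $\BO_H=\BO\cap\Fh^\perp$ for every $H$.
\end{enumerate}
\end{thm}

The theorem applies to restrictions and to tensor products in all types. It is a finite field form of the principle that quantization commutes with reduction \cite{GuS82}. Over local fields, the set $\BO\cap\Fh^\perp$ appears in the necessary condition for distinction of Gourevitch and Sayag \cite{GS21} and in the finiteness criterion of Aizenbud and Gourevitch \cite{AG}.

Parts (1) and (2) are deduced from a result for each Lusztig series. Such a series $\ScE(k,\CL)$ is labelled by a Kummer local system $\CL$ on a maximal torus. In Section~\ref{sec:char} we define a closed subset $\BO_{H,\CL}\subset\BO_H$ by keeping only the Lagrangians that come from $H$-equivariant $\CL$-twisted perverse sheaves on the complex flag variety.

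\begin{thm}\label{thm:series}
Suppose that $G$ has connected centre. There are $r,C,m$ as above such that the following holds for every $R[1/r]$-field $k$, every series $\ScE(k,\CL)$ and every nilpotent orbit $\BO$. Put $\delta=\dim\BO_{H,\CL}-\frac12\dim\BO$.
\begin{enumerate}
\item Every $\rho\in\ScE(k,\CL)$ with wave front set $\BO$ has $\dim\rho^{H(k)}\le C|k|^\delta$.
\item If $\BO_{H,\CL}\neq\emptyset$ and $m$ divides $[k':k]$, then some $\rho\in\ScE(k',\CL)$ with wave front set $\BO$ has $\dim\rho^{H(k')}\ge C^{-1}|k'|^\delta$.
\end{enumerate}
\end{thm}

Our strategy is to treat a multiplicity as the rank of a matrix whose entries are Frobenius traces of a complex on a product $X\times Y$. We show that the order of such a rank is governed by the projection of the singular support to $T^*X$. The method is modelled on Lusztig's asymptotic ring \cite{Lu87}. The dimension of that projection replaces the $a$-function, and analogues of the Duflo involutions provide approximate projectors. As in \cite{MM11}, they are detected by an adjunction morphism. The other main inputs are Shoji's theorem on character sheaves \cite{Sh95} and the results of Gabber and Losev on associated varieties \cite{Lo17}.

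For a concrete case, let $G$ be simple of type $D$ or $E$. The minimal orbit $\BO_{\min}$ is special but not Richardson. It is the wave front set of a single unipotent representation, the minimal one. Its conic Lagrangians are the cones over the Legendrian subvarieties of the adjoint variety $\mathbb P(\BO_{\min})$. So Theorem~\ref{thm:main} gives

\begin{cor}
Let $k$ be an $R[1/r]$-field. The minimal unipotent representation of $G(k')$ is distinguished for some finite extension $k'/k$ if and only if $H$ preserves a Legendrian subvariety of the adjoint variety.
\end{cor}

We do not treat small characteristic. We also do not compute leading coefficients, or decide which members of a family attain the maximal order. The field extension in the lower bounds cannot be omitted (Example~\ref{ex:torus}).

Section~\ref{sec:prelim} contains the background on singular supports, reduction modulo $p$ and character sheaves. Section~\ref{sec:rank} estimates the ranks of trace matrices. Section~\ref{sec:lag} studies the varieties $\BO_{H,\CL}$ and $\BO_H$, and Section~\ref{sec:main} proves the two theorems.

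{\bf Notation.}
Complexes are bounded and constructible, with coefficients in $\ov\BQ_\ell\cong\BC$, and live on smooth irreducible varieties. A \emph{constituent} of $K$ is a simple subquotient of some $\pH^iK$. We write $D$ for Verdier duality, $\SSu$ for singular support and $\CC$ for characteristic cycle. We often describe a complex by the formula for its trace function, so that substitution, product and sum stand for $f^*$, $\otimes$ and $f_!$. For a matrix $A$, we write $A^\dagger$ for its adjoint, $\|A\|$ for its operator norm and $\|A\|_2$ for its Hilbert--Schmidt norm.

\section{Singular Supports and Wave Front Sets}\label{sec:prelim}

\subsection{Kernels and Their Levels}

Here varieties are complex. For $K$ on $X\times Y$ and $L$ on $Y\times Z$, put
$$(K\circ L)(a,c)=\sum_bK(a,b)L(b,c),$$
and let $K^*$ be $DK$ viewed on $Y\times X$. Let $\Sigma(K)\subset T^*X\times Y$ and $C(K)\subset T^*X$ be the closures of the projections of $\SSu(K)$. Both are unchanged by $D$, and both are the unions of the corresponding sets for the constituents of $K$. The \emph{level} of $K$ is
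$$t(K)=\dim C(K)-\dim X.$$
If $\Lambda$ is a Lagrangian subspace of a sum $E_1\oplus E_2$ of symplectic spaces, the numbers $\dim\mathrm{pr}_i\Lambda-\frac12\dim E_i$ for $i=1,2$ are equal and nonnegative. Hence $t(K)=t(K^*)\ge0$ for $K\ne0$.

\begin{lm}\label{lm:mono}
Let $K$ be a complex on $X\times Y$.
\begin{enumerate}
\item If $f$ is a morphism acting on the second factor, then $\Sigma(f^*K)\subset f^{-1}\Sigma(K)$ and $\Sigma(f_!K)\subset\ov{f\Sigma(K)}$. Tensoring with a complex pulled back from $Y$ does not enlarge $\Sigma(K)$.
\item $C(K\circ L)\subset C(K)$ and $t(K\circ L)\le\min\{t(K),t(L)\}$.
\item $C(K)$ is the closure of $\bigcup_{b\in Y}\SSu(K|_{X\times b})$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Smooth pull-backs, proper direct images and external products are covered by \cite[\S5.4]{KS90}. Let $j$ be the inclusion of the complement of a divisor of $Y$ with local equation $g$. For perverse $P$, the set $\SSu(j_!P)$ is the limit of $\SSu(P)+s\,d\log g$ as $s\to0$ \cite[Theorem 3.2]{Gi86a}. As $d\log g$ has no component along $X$, the assertion holds for $j_!$. Every morphism is such an inclusion followed by a proper map, which settles $f_!$. The triangle $j_!j^*K\to K\to i_*i^*K$ settles restriction to a smooth divisor. Repeating this locally gives restriction to any smooth subvariety, and factoring through the graph gives $f^*$. A tensor product is a restriction of an external product.

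(2) This follows from (1) and the symmetry of the level.

(3) The union lies in $C(K)$ by (1). For $b$ in a dense open set $Y^\circ$, the slice $X\times b$ is non-characteristic. Restriction to it is then $t$-exact up to shift and compatible with characteristic cycles, which are effective for perverse sheaves. So $\SSu(K|_{X\times b})$ is the projection of the part of $\SSu(K)$ over $b$. This proves (3) over $Y^\circ$. By noetherian induction (3) holds over each stratum of some stratification of $Y$, and we conclude by applying (1) to the extensions by zero.
\end{proof}

We also need an adjunction, valid over any algebraically closed field. For $x,y$ on $X\times Y$ and $M$ on $X\times X$, there is an isomorphism, natural in $M$,
\begin{equation}\label{eq:adj}
\Hom(x\circ y^*,M)=\Hom\bigl(x,D(DM\circ Dy)\bigr).
\end{equation}
Indeed, both sides are dual to $H^0_c$ of $x\otimes y^*\otimes DM$ on $X\times Y\times X$. Let $\Delta$ be the diagonal of $X$, and put $\omega_\Delta=D\Delta_*\ov\BQ_\ell$. Then $\Hom(K,\omega_\Delta)=H^0_c(\Delta^*K)^\vee$, and for $M=\omega_\Delta$ the right side of \eqref{eq:adj} is $\Hom(x,y)$. Taking $x=y$, we see that the identity of $x$ factors through $D(D(x\circ x^*)\circ Dx)$. Replace $x$ by $Dx$ and dualize:
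\begin{equation}\label{eq:summand}
x\text{ is a direct summand of }D\bigl(Dx\circ(Dx)^*\bigr)\circ x.
\end{equation}

\subsection{Reduction Modulo $p$}\label{sec:red}

Uniform bounds will be proved by examining sequences. Fix a sequence of $R$-fields $k_\nu$ such that each nonzero element of $R$ has nonzero image in $k_\nu$ for large $\nu$. Fix also a nonprincipal ultrafilter on the indices. All assertions are meant for almost all $\nu$, and ``bounded'' means independently of $\nu$.

After inverting an element, $R$ is smooth over $\mathbb Z$. As in \cite[\S6.1]{BBD}, choose strictly henselian discrete valuation rings $R\subset S_\nu\subset\BC$ with residue fields $\ov k_\nu$, compatibly with $R\to k_\nu$. Let $\Omega\subset\BC$ be the algebraic closure of the fraction field of $R$. By Hensel's lemma, each element of $\Omega$ lies in almost all $S_\nu$. So any finite diagram of $\Omega$-varieties has good reduction over almost all $S_\nu$.

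A \emph{system} on an $\Omega$-variety $X$ is a sequence of complexes on $X_{S_\nu}$ whose cohomology sheaves are lisse along one fixed stratification of $X$, with bounded ranks and degrees. It has \emph{complex fibres} and \emph{special fibres}. We call it \emph{simple} if both are simple perverse sheaves.

\begin{lm}\label{lm:sys}
Systems are stable under $f^*$, $f_!$, $\otimes$ and duality relative to $S_\nu$, and these operations commute with passage to both fibres. For a system $K$ and each $i$, the constituents of $\pH^i$ of the two fibres are, with multiplicities, the fibres of the same finite list of simple systems. A simple system is determined by either fibre.
\end{lm}
\begin{proof}
Let $U$ be the complement of a relative normal crossings divisor in a smooth proper scheme over a smooth $S_\nu$-scheme. The generic characteristic is zero, so by Abhyankar's lemma every lisse sheaf $L$ on $U$ is tame along the divisor. Hence its direct images on the base are lisse and commute with base change. Its direct images on the compactification are lisse along the strata of the divisor and commute with base change \cite{Il77}. These statements hold for all $L$ at once.

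Given $f$ and a stratification, resolution of singularities over $\Omega$ and noetherian induction cut $f$ into finitely many pieces of this form. This treats $f_!$. For the inclusion $j$ of a stratum, $Dj_!L$ is a shifted twist of $Rj_*L^\vee$, which is computed on a resolution of the closure of the stratum. This treats $D$. The ranks stay bounded, as one sees by triangulating the complex fibres.

Perverse truncations and intermediate extensions are built from boundedly many of these operations and ordinary truncations. So they exist for systems and commute with passage to the fibres. By the first paragraph, a lisse sheaf on a connected stratum $U_{S_\nu}$ has the same global sections as its two fibres. Thus the fundamental group of either fibre maps onto that of $U_{S_\nu}$. The intermediate extension of an irreducible lisse sheaf is therefore simple on both fibres and determined by either. Induction on the support gives the finite list.
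\end{proof}

The singular supports of the complex fibres of a system lie in a fixed finite union of conormal varieties, so they are the same for almost all $\nu$. Hence a system has a singular support and a level.

We now drop the index $\nu$ and write $q=|k|$ and $v=q^{1/2}$. A sequence of numbers or matrices is \emph{moderate} if its norm is $O(q^N)$ for some $N$, and \emph{negligible} if its norm is $O(q^{-N})$ for all $N$. We write $a\gg b$ for $b=O(a)$.

Give the special fibres of $X$ and $Y$ structures over $k$. If the special fibre of a system $K$ on $X\times Y$ is given the structure of a mixed complex over $k$, its trace function is an $X(k)\times Y(k)$ matrix $[K]$. We have $[K\circ L]=[K][L]$. Call a simple system \emph{basic} if it admits a pure structure of weight $0$. We fix one; another choice multiplies the matrix by a number of absolute value $1$.

A simple mixed perverse sheaf is pure, and has zero trace function unless it is geometrically simple \cite[\S5.3]{BBD}. Therefore
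\begin{equation}\label{eq:dec}
[K]=\sum_zc_z[z],
\end{equation}
where $z$ runs through the basic constituents of $K$. Each $c_z$ is a sum of boundedly many numbers of absolute value $v^w$, where $w$ runs through the weights with which $z$ occurs in the $\pH^iK$.

For basic $x$ and $y$, the matrix $[x]^\dagger$ is the trace function of $x^*$ with the dual structure, and
\begin{equation}\label{eq:orth}
\tr\bigl([x][y]^\dagger\bigr)=\delta_{xy}+O(v^{-1}).
\end{equation}
These are standard consequences of the theorems of Deligne and Gabber \cite[\S\S1.7--1.8]{Ka05}. The Betti numbers in the error term are bounded by Lemma~\ref{lm:sys}. In particular the coefficients of a finite combination $\sum c_z[z]$ are unique, and they are negligible if the combination is.

\subsection{Character Sheaves}\label{sec:char}

Assume that $G$ has connected centre. Let $B=TU$ be a Borel subgroup and $W$ the Weyl group. Put $\CB=G/B$ and $\TB=G/U$, and let $\mu\colon T^*\CB\to\CN\subset\Fg^*$ be the Springer resolution.

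Let $\CL$ be a rank one local system of finite order on $T$. A complex $F$ on $\TB$ is \emph{$\CL$-twisted} if its pull-back by the action of $T$ is $\CL\boxtimes F$. On $\TB\times\TB$ we use the twist $\CL\boxtimes\CL^{-1}$. Singular supports of twisted complexes are pulled back from $T^*\CB$ or $T^*\CB\times T^*\CB$, and we regard them as subsets of these. Levels are not affected. Put
$$V(F)=\mu(\SSu F),\qquad V(K)=\mu(C(K)).$$
These sets are closed because $\mu$ is proper. Equivariance under a connected group, twisted or not, passes to constituents.

An \emph{$(H,\CL)$-sheaf} is a simple perverse sheaf on $\TB$ which is $H$-equivariant and $\CL$-twisted. Define $\BO_{H,\CL}$ to be the closure in $\BO$ of
$$
\bigcup\bigl\{V(F)\cap\BO\ :\ F\text{ is an $(H,\CL)$-sheaf with }V(F)\subset\ov\BO\bigr\}.
$$
A Kummer local system over $\ov k$ lifts to $S_\nu$, and so gives such an $\CL$. This $\CL$ is well defined up to automorphisms of the coefficient field, which do not change $\BO_{H,\CL}$. In particular it does not matter whether a Lusztig series is labelled by $\CL$ or by $\CL^{-1}$.

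The simple $G$-equivariant twisted perverse sheaves on $\TB\times\TB$ are intermediate extensions $\IC_w$ of rank one local systems, indexed by the stabilizer $W_\CL$ of $\CL$ in $W$. The complex $\IC_w(gb,b)$ on $G\times\TB$ descends to a complex $J_w$ on $G\times\CB$. Put
$$\ch_w(g)=\sum_{b\in\CB}J_w(g,b).$$
For any sequence $\CL_\nu$, of bounded order or not, $\IC_w$, $J_w$ and $\ch_w$ are systems. Identify $T^*G$ with $G\times\Fg^*$ by the moment map for left translations. Lemma~\ref{lm:mono} gives
\begin{equation}\label{eq:ssch}
\SSu(\ch_w)\subset G\times V(\IC_w).
\end{equation}

The following known results are all that we use about wave front sets.

\begin{pro}\label{pro:known}
There is a constant $c$, depending only on the root datum, such that the following holds in large characteristic. Let $\rho\in\ScE(k,\CL)$ have wave front set $\BO$.
\begin{enumerate}
\item $c^{-1}q^{\dim\BO/2}\le\dim\rho\le c\,q^{\dim\BO/2}$.
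\item The character of $\rho$ is a combination of at most $c$ trace functions of character sheaves of weight $0$, with coefficients of absolute value at most $q^c$. Each of these sheaves is geometrically a direct summand of a shift of $\ch_w$, for some $w$ with $V(\IC_w)=\ov\BO$.
\end{enumerate}
\end{pro}

Part (1) comes from the degree formulas of \cite{Lu84} and \cite[Theorem 11.2]{Lu92}. For (2), the family of $\rho$ corresponds to a two-sided cell of $W_\CL$. By Shoji \cite{Sh95}, it spans the same space as the trace functions of the Frobenius-stable character sheaves attached to this cell. Those are summands of shifts of $\ch_w$ with $w$ in the cell \cite[\S16]{Lu85}. Finally, the wave front set and the dense orbit in $V(\IC_w)$ are given by the same recipe: truncated induction of the special representation from $W_\CL$ to $W$, followed by the Springer correspondence. See \cite[Theorem 11.2]{Lu92} for the first and \cite{BV,BB85} for the second.

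\section{Ranks of Trace Matrices}\label{sec:rank}

\subsection{Two Vanishing Lemmas}

We prove the next two lemmas over $\BC$. By Lemma~\ref{lm:sys} they also hold for special fibres of systems.

\begin{lm}\label{lm:amp}
Let $x$ on $X\times Y$ and $y$ on $Y\times Z$ be perverse. If $z$ is a constituent of $\pH^i(x\circ y)$, then $i\le-t(z)$.
\end{lm}
\begin{proof}
We only use that $x,y\in\pD^{\le0}$, so after extending by zero we may take $Y$ projective. The complex $x$ is an iterated extension of complexes $\iota_!L[n]$. Here $\iota\colon U\to X\times Y$ is the inclusion of a smooth irreducible subvariety, $L$ is a local system, $n\ge\dim U$, and $U$ maps smoothly to a smooth locally closed subvariety $Y'\subset Y$. Since $z$ occurs in degree $i$ for one of these pieces, we may assume $x=\iota_!L[n]$.

Put $d=\dim Y'$ and $M=x\otimes y$ on $X\times Y\times Z$. The pull-back of $y$ to $U\times Z$ lies in $\pD^{\le\dim U-d}$, so $M\in\pD^{\le-d}$. Each component of $\SSu(x)$ is the conormal variety of some $Q\subset X\times\ov{Y'}$. Over a general point $b$ of the image of $Q$ in $Y$, it projects to the conormal variety of the fibre $Q_b\subset X$. Hence $\dim\Sigma(x)\le\dim X+d$.

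Choose a component $\Lambda$ of $\SSu(z)$ whose projection to $T^*X$ has dimension $\dim X+t(z)$. Let $\zeta$ be a general point of $\Lambda$, lying over $a\in X\times Z$, and let $\xi$ be its image in $T^*X$. The fibre $\Sigma_\xi\subset Y$ of $\Sigma(x)$ over $\xi$ has dimension at most $d-t(z)$.

Let $f$ be a holomorphic function near $a$ with $f(a)=0$, such that the graph of $df$ meets $\SSu(x\circ y)$ transversally at $\zeta$. The perverse vanishing cycle functor $\phi_f$ is $t$-exact, and $\phi_f(x\circ y)$ is supported at $a$. Since $\phi_fz\neq0$, the stalk of $\phi_f(x\circ y)$ at $a$ has nonzero $H^i$. By proper base change this stalk is $R\Gamma(Y,P)$, where $P=(\phi_fM)|_{a\times Y}$ lies in $\pD^{\le-d}$.

The complex $\phi_fM$ is supported where $df\in\SSu(M)$ \cite[\S8.6]{KS90}. By Lemma~\ref{lm:mono}(1), $P$ is therefore supported on $\Sigma_\xi$. So the support of $\mathcal H^jP$ has dimension at most $\min\{-d-j,\ d-t(z)\}$. It follows that $H^i(Y,P)=0$ for
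$$i>j+(-d-j)+(d-t(z))=-t(z).\qedhere$$
\end{proof}

\begin{lm}\label{lm:trace}
If $z$ is perverse on $X\times X$, then $H^i_c(\Delta^*z)=0$ for $i>t(z)$.
\end{lm}
\begin{proof}
Put $n=\dim X$ and $P=\Delta_*\ov\BQ_\ell[n]$. The dual of $H^i_c(\Delta^*z)$ is
$$\mathrm{Ext}^{n-i}(z,P)=H^{n-i}\bigl(T^*(X\times X),\mu hom(z,P)\bigr).$$
The complex $\mu hom(z,P)[2n]$ is perverse \cite[Corollary 10.3.20]{KS90}. It is supported on $\SSu(z)\cap\SSu(P)$, which embeds in $C(z)$ and so has dimension at most $n+t(z)$. A perverse sheaf with support of dimension at most $e$ has no cohomology sheaves in degrees below $-e$. Hence $\mu hom(z,P)$ lies in degrees $\ge n-t(z)$.
\end{proof}

Let $x,y,z$ be basic. By Deligne's theorem, $\pH^i(x\circ y)$ and $H_c^i(\Delta^*z)$ have weights $\le i$. So the two lemmas and \eqref{eq:dec} give
\begin{gather}
[x][y]=\sum_{t(z)\le\min\{t(x),t(y)\}}h_z[z],\qquad h_z=O(v^{-t(z)}),\label{eq:prod}\\
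\tau_z:=v^{-t(z)}\tr[z]=O(1).\label{eq:tau}
\end{gather}

\subsection{Approximate Projectors}

Call a basic $z$ on $X\times X$ a \emph{Duflo kernel} if $\tau_z$ is not $O(v^{-1})$. Then $H^{t(z)}_c(\Delta^*z)\ne0$, and $z^*$ is a Duflo kernel too.

\begin{lm}\label{lm:duflo}
Let $x,y$ be basic on $X\times Y$ and let $z$ be a Duflo kernel. The coefficient of $[z]$ in $[x][y]^\dagger$ is $O(v^{-t(z)-1})$, unless $x=y$ and $t(z)=t(x)$.
\end{lm}
\begin{proof}
We work on the special fibre. The complex $K=x\circ y^*$ has weights $\le0$. Choose morphisms $0=K_0\to K_1\to\dots\to K_n=K$ over $k$ whose cones $E_j$ are the simple subquotients of the $\pH^iK$, placed in degree $i$. Each $E_j$ is pure of weight $\le0$. By Lemmas~\ref{lm:amp} and~\ref{lm:trace}, $H^i_c(\Delta^*E_j)=0$ for $i>0$, and so the same holds for each $K_j$.

Suppose that the coefficient is not $O(v^{-t(z)-1})$. Then some $E=E_j$ has weight $0$ and is geometrically $z[t(z)]$. Since $H^0_c(\Delta^*E)\neq0$, there is a nonzero morphism $\varphi\colon E\to\omega_\Delta$ over $\ov k$. Its composite with $K_j\to E$ is nonzero, because
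$$\Hom(K_{j-1}[1],\omega_\Delta)=H^1_c(\Delta^*K_{j-1})^\vee=0.$$

The cone $K'$ of $K_j\to K$ has weights $\le0$. The obstruction to extending $K_j\to E$ to $K$ lies in $\Hom^1(K',E)$ and is defined over $k$. It therefore vanishes over $\ov k$ \cite[5.1.15]{BBD}. We obtain a nonzero morphism $K\to\omega_\Delta$ which factors through $E$.

By \eqref{eq:adj}, some nonzero morphism $x\to y$ factors through $D(DE\circ Dy)$. Thus $x=y$, and $x$ is a direct summand of $D(DE\circ Dy)$. Lemmas~\ref{lm:sys} and~\ref{lm:mono} give $t(x)\le t(z)$. The opposite inequality is part of \eqref{eq:prod}.
\end{proof}

Let $\CI_t$ be the set of finite combinations $\sum c_z[z]$ with moderate coefficients and $t(z)\le t$, on any product of two varieties. Thus $\CI_{-1}=0$. By \eqref{eq:prod}, $\CI_t$ is stable under multiplication on either side by any $\CI_s$.

Fix $t\ge0$, and put $\hat z=v^t[z]$ for basic $z$ of level $t$. Let $\CA$ be the set of matrices
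$$a=\sum_{t(z)=t}a_z\hat z+a',\qquad a_z=O(1),\quad a'\in\CI_{t-1}.$$
The first sum is the \emph{leading part} of $a$. Its Hilbert--Schmidt norm is $O(v^t)$. The set $\CA$ is closed under $\dagger$, and by \eqref{eq:prod} under products. Write $a\equiv b$ if $a-b\in v^{-1}\CA$. For numbers, $\equiv$ means equality up to $O(v^{-1})$. Define
$$(a,b)=\sum_{t(z)=t}a_z\ov{b_z},\qquad\tau(a)=\sum_{t(z)=t}a_z\tau_z.$$

For $x,y$ of level $t$, expand the left side of \eqref{eq:orth} as $\sum h_z\tr[z]$. Each term with $t(z)<t$ is $O(v^{-1})$. This follows from Lemma~\ref{lm:duflo} and \eqref{eq:tau} if $z$ is a Duflo kernel, and from \eqref{eq:prod} otherwise. The remaining terms add up to $\tau(\hat x\hat y^\dagger)$. Hence, for $a,b,c\in\CA$,
\begin{equation}\label{eq:form}
\tau(ab^\dagger)\equiv(a,b),\qquad(ab,c)\equiv\tau(abc^\dagger)\equiv(a,cb^\dagger).
\end{equation}

\begin{lm}\label{lm:unit}
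For each $a\in\CA$ there is $u\in\CA$, equal to its leading part, with $u^\dagger=u$, $u^2\equiv u$ and $ua\equiv a$.
\end{lm}
\begin{proof}
Choose a finite $*$-stable set $\CD$ of Duflo kernels of level $t$ which contains all those occurring in $x\circ x^*$, for every $x$ in the leading part of $a$. Put
$$u=\sum_{z\in\CD}\ov{\tau_z}\,\hat z.$$
Each summand is independent of the chosen pure structure, so $u^\dagger=u$.

For basic $x,y$ of level $t$ we have $(u\hat x,\hat y)\equiv(u,\hat y\hat x^\dagger)$. By Lemma~\ref{lm:duflo} this is $\equiv0$ when $y\ne x$. Therefore
$$u\hat x\equiv c_x\hat x,\qquad c_x=(u,\hat x\hat x^\dagger).$$
The number $c_x$ is real, since both arguments are self-adjoint. If $x$ occurs in the leading part of $a$, the choice of $\CD$ gives $c_x\equiv\ov{\tau(\hat x\hat x^\dagger)}\equiv1$. So $ua\equiv a$. For $z\in\CD$, \eqref{eq:form} gives
$$c_z\tau_z\equiv\tau(u\hat z)\equiv(u,\hat z^\dagger)=\ov{(u,\hat z)}=\tau_z.$$
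Hence $u^2\equiv\sum c_z\ov{\tau_z}\hat z\equiv u$.
\end{proof}

\subsection{The Rank Estimate}

Say that a matrix has \emph{approximate rank $O(q^t)$} if, for every $N$, it is the sum of a matrix of rank $O(q^t)$ and a matrix of norm $O(q^{-N})$. The constants may depend on $N$. This property is preserved by sums and by multiplication with moderate matrices. For an orthogonal projector it means that the rank itself is $O(q^t)$.

\begin{pro}\label{pro:rank}
\begin{enumerate}
\item Every element of $\CI_t$ has approximate rank $O(q^t)$.
\item Let $A=\sum c_z[z]$ have moderate coefficients. If $c_x$ is not negligible, then $\rk A\gg q^{t(x)}$.
\end{enumerate}
\end{pro}
\begin{proof}
(1) We use induction on $t$. It suffices to treat $a\in\CA$. Take $u$ as in Lemma~\ref{lm:unit}. Since $\|u\|_2=O(v^t)$, only $O(q^t)$ eigenvalues $\lambda$ of $u$ satisfy $|\lambda|\ge\frac12$.

Put $n=2t+2$. The matrix $(u^2-u)^n$ lies in $v^{-n}\CA$. So it is the sum of an element of $\CI_{t-1}$ and a matrix of norm $O(v^{t-n})=O(v^{-n/2-1})$. By induction, all but $O(q^{t-1})$ eigenvalues satisfy $|\lambda^2-\lambda|\le v^{-1/2}$. Hence all but $O(q^t)$ eigenvalues satisfy $|\lambda|\le2v^{-1/2}$.

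Fix $N$. As $a$ is moderate, there is a $j$ such that $u^ja$ is within $O(q^{-N})$ of a matrix of rank $O(q^t)$. By Lemma~\ref{lm:unit},
$$a=u^ja+v^{-1}a_1\qquad\text{with }a_1\in\CA.$$
Repeat the argument with $a_1$ and a new $u$, and continue. After $t+2N$ steps the remainder is the sum of an element of $\CI_{t-1}$ and a matrix of norm $O(q^{-N})$. The induction hypothesis finishes the proof.

(2) Let $t\ge t(x)$ be the largest level that carries a non-negligible coefficient. Rescale $A$ so that the largest coefficient of an element $\hat z$ of level $t$ has absolute value $1$. The scaling factor is moderate, so $A$ now differs negligibly from some $a\in\CA$ with $(a,a)\ge1$.

Let $b$ be the leading part of $aa^\dagger$. Then $\|b\|_2^2=O(q^t)$, and $|\tr b|=q^t|\tau(aa^\dagger)|\gg q^t$ by \eqref{eq:form}. By (1), for any $N$ there is a matrix $b'$ with
$$\|b-b'\|=O(q^{-N}),\qquad\rk b'\le\rk A+O(q^{t-1}).$$
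For large $N$ the two estimates for $b$ hold for $b'$ as well. The inequality $|\tr b'|^2\le\rk b'\cdot\|b'\|_2^2$ gives $\rk b'\gg q^t$, and so $\rk A\gg q^t$.
\end{proof}

The following consequence allows us to separate wave front sets.

\begin{lm}\label{lm:small}
Let a connected group $\Gamma$ act on $X$, compatibly with the $k$-structures. Let $z$ be basic on $X\times Y$, and suppose that $C(z)$ lies in a $\Gamma$-stable closed set of dimension at most $\dim X+s$. If $\pi$ is an irreducible representation of $\Gamma(k)$ with $\dim\pi\gg q^{s+1}$, then the $\pi$-isotypic projection $e_\pi[z]$ is negligible.
\end{lm}
\begin{proof}
The kernel $z(\gamma^{-1}a,b)$ on $X\times(\Gamma\times Y)$ has level at most $s$. So its matrix $A$ has approximate rank $O(q^s)$. The operator $AA^\dagger$ commutes with $\Gamma(k)$, and hence each of its eigenvalues on the $\pi$-isotypic part has multiplicity at least $\dim\pi$. These eigenvalues must be negligible. Thus $e_\pi A$ is negligible, and $e_\pi[z]$ is a submatrix of it.
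\end{proof}

\section{Invariant Lagrangians}\label{sec:lag}

In this section everything is over $\BC$. Fix a nilpotent orbit $\BO$. The fibres of $\mu$ over $\BO$ have pure dimension $d=\dim\CB-\frac12\dim\BO$. On any subvariety of $\mu^{-1}(\BO)$, the symplectic form of $T^*\CB$ agrees with the pull-back of that of $\BO$ \cite[Chapter 3]{CG97}.

\subsection{A Finite Description of $\BO_{H,\CL}$}

\begin{lm}\label{lm:slice}
Let $\Lambda\subset T^*\CB\times T^*Y$ be a conic Lagrangian, and let $P$ be the closure of its projection to $T^*\CB$. Suppose that $\mu(P)$ lies in $\ov\BO$ and meets $\BO$. Then $\mu(P)$ is the closure of a union of conic Lagrangians of $\BO$, and
$$\dim P-\dim\CB=\dim\mu(P)-\tfrac12\dim\BO.$$
\end{lm}
\begin{proof}
Write $\Lambda$ as the conormal variety of $Q\subset\CB\times Y$. The conormal varieties of the general nonempty fibres $Q_b\subset\CB$ lie in $P$ and cover a dense open subset of it. So a general point of $P$ lies on a conic Lagrangian $\Lambda'\subset P$ of $T^*\CB$. The variety $\mu(\Lambda')\cap\BO$ is isotropic and has dimension at least $\dim\CB-d=\frac12\dim\BO$. Hence it is Lagrangian, and the fibres of $\Lambda'$ over it have dimension $d$. The general fibres of $P\to\mu(P)$ therefore have dimension $d$ too.
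\end{proof}

Taking $Y$ to be a point and $\Lambda$ a component of the singular support of an $(H,\CL)$-sheaf, we get
\begin{equation}\label{eq:incl}
\BO_{H,\CL}\subset\BO_H.
\end{equation}

\begin{lm}\label{lm:dense}
Let $z$ be a simple twisted perverse sheaf on $\TB\times\TB$. If $V(z)$ lies in $\ov\BO$ and meets $\BO$, then $V(z)\cap\BO$ is dense in $V(z)$.
\end{lm}
\begin{proof}
By the Riemann--Hilbert correspondence and Beilinson--Bernstein localization at a regular dominant twist, $z$ corresponds to a simple $\Fg\oplus\Fg$-module. Its associated variety is $(\mu\times\mu)(\SSu z)$ \cite{BB85}. By \cite[Theorem 1.1]{Lo17}, this variety has a dense open subset inside a single orbit $\BO_1\times\BO_2$. So $V(z)\cap\BO_1$ is dense in $V(z)$, and the hypotheses force $\BO_1=\BO$.
\end{proof}

Define kernels on $\TB\times\TB$ by
$$K_w(b,b')=\sum_{h\in H}\IC_w(b,h^{-1}b').$$
They are twisted, and $H$-equivariant in the first variable. By Lemma~\ref{lm:mono}, $V(K_w)\subset V(\IC_w)$. Let $\CZ$ be the finite set of constituents of those $K_w$ for which $V(\IC_w)=\ov\BO$.

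\begin{pro}\label{pro:finite}
$\BO_{H,\CL}=\bigcup_{z\in\CZ}V(z)\cap\BO$.
\end{pro}
\begin{proof}
For $z\in\CZ$, the constituents of the slices $z|_{\TB\times b'}$ are $(H,\CL)$-sheaves $F$ with $V(F)\subset\ov\BO$. So $V(z)\cap\BO\subset\BO_{H,\CL}$ by Lemma~\ref{lm:mono}(3).

Conversely, let $F$ be an $(H,\CL)$-sheaf such that $V(F)$ lies in $\ov\BO$ and meets $\BO$. Put $x(b,g)=F(g^{-1}b)$ on $\TB\times G$, and $K=D(Dx\circ(Dx)^*)$. The complex $K$ is $G$-equivariant and twisted, and $V(K)\subset\ov\BO$ by Lemma~\ref{lm:mono}(2). Restricting \eqref{eq:summand} to $g=1$ shows that $F$ is a summand of $K\circ F$. Hence $F$ is a constituent of $\IC_w\circ F$ for some $w$ with $V(\IC_w)\subset\ov\BO$. Since $V(\IC_w)$ is $G$-stable and contains $V(F)$, it equals $\ov\BO$.

The $H$-equivariance of $F$ gives
$$K_w\circ F\cong(\IC_w\circ F)\otimes R\Gamma_c(H).$$
Thus $F$ is a constituent of $K_w\circ F$, and $V(F)\subset V(K_w)$.
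\end{proof}

\subsection{Special Orbits}

For the trivial local system, every invariant Lagrangian in a special orbit comes from a sheaf.

\begin{pro}\label{pro:special}
If $\BO$ is special and $\CL$ is trivial, then $\BO_{H,\CL}=\BO_H$.
\end{pro}
\begin{proof}
We may work on $\CB$. As $\BO$ is special, there is a $w$ with $V(\IC_w)=\ov\BO$ \cite{BV,BB85}. Let $L\subset\BO$ be an $H$-stable conic Lagrangian and $e$ a smooth point of $L$. In view of \eqref{eq:incl}, we must show that $L\subset\BO_{H,\CL}$.

Let $\widetilde S\subset T^*\CB$ be the preimage of a Slodowy slice at $e$. It is smooth of dimension $2d$. Its intersection form on $M=H_{2d}(\mu^{-1}(e),\BQ)$ is nondegenerate because $\mu$ is semismall \cite{dCM02}. The form is invariant under the component group $A$ of the stabilizer of $e$, so it is also nondegenerate on $M^A$.

A local section of $G\to\BO$ identifies an analytic neighbourhood of $\mu^{-1}(e)$ with an open subset of $\BO\times\widetilde S$. The cycle $\CC(\IC_w)$ is effective and $G$-invariant. After a change of sign in the second factor, it is supported on pairs with a common image in $\ov\BO$. Near $e$ it therefore has the form $\Delta_\BO\times\kappa$, with $\kappa\in M\otimes M$ effective and nonzero. By effectivity, the average of $\kappa$ over $A\times A$ is nonzero. Viewing $\kappa$ as an endomorphism of $M$ through the intersection form, we find $\beta\in M^A$ with $\kappa(\beta)\ne0$.

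The class $\beta$ defines a $G$-invariant family of cycles in the fibres of $\mu$ over $\BO$. Let $\zeta$ be the closure of its total space over $L$. This is an $H$-invariant conic Lagrangian cycle in $T^*\CB$. So it is the characteristic cycle of an $H$-invariant constructible function, and we can write $\zeta=\sum a_i\CC(F_i)$ with $a_i\in\BQ$ and $H$-equivariant complexes $F_i$.

Characteristic cycles turn $\IC_w\circ(-)$ into convolution with $\CC(\IC_w)$, up to sign (\cite{Gi86b}, \cite[\S9.4]{KS90}). Convolution of cycles is local over $\CN$. Near $e$ we have $\zeta=L\times\beta$, and so there
$$\sum a_i\CC(\IC_w\circ F_i)=\pm L\times\kappa(\beta)\neq0.$$
Hence some constituent $F$ of some $\IC_w\circ F_i$ has $L\subset V(F)$. It is $H$-equivariant, and $V(F)\subset\ov\BO$ by Lemma~\ref{lm:mono}(2).
\end{proof}

\subsection{Coisotropic Subvarieties}

Recall that a closed subvariety of $\BO$ is coisotropic if and only if its ideal in $\BC[\ov\BO]$ is closed under the Poisson bracket.

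\begin{pro}\label{pro:coiso}
Theorem~\ref{thm:main}(3) holds.
\end{pro}
\begin{proof}
Let $\BO$ be the Richardson orbit of a parabolic subgroup $P$. The moment map of $T^*(G/P)$ is a finite symplectic covering over $\BO$. The preimage of $\Fh^\perp$ is the union of the conormal bundles of the $H$-orbits in $G/P$. Their images are $H$-stable conic Lagrangians which cover $\BO\cap\Fh^\perp$.

Now let $H$ be reductive. The ideal of $\BO_H$ is an intersection of ideals of Lagrangians, so $\BO_H$ is coisotropic. Put $Z=\ov\BO\cap\Fh^\perp$, and let $\pi\colon Z\to Z/\!/H$ be the quotient map.

We first show that $Z\times_\pi Z$ is an isotropic relation. By this we mean that its intersection with any product of two orbits is isotropic for the difference of the symplectic forms. Composites and transposes of isotropic relations are isotropic. The relation $\{(\xi,h\xi):\xi\in Z,\ h\in H\}$ is isotropic because the moment map of $H$ vanishes on $Z$.

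For a cocharacter $\gamma$ of $H$, the relation $\{(\xi,\lim_{s\to0}\gamma(s)\xi)\}$ is also isotropic. To see this, lift an irreducible variety of such points $\xi$ to a variety $Y\subset T^*\CB$. Since $\mu$ is proper, after shrinking $Y$ the action of $\gamma$ extends to a morphism $\mathbb A^1\times Y\to T^*\CB$. The pull-back of the symplectic form to $s\times Y$ is independent of $s\ne0$, so it has the same value at $s=0$.

By the Hilbert--Mumford theorem, finitely many relations of these two kinds join each point of $Z$ to the closed orbit in its fibre of $\pi$. Hence $Z\times_\pi Z$ is isotropic.

Let $Q_0\subset\BO\cap\Fh^\perp$ be irreducible and coisotropic. Consider the Euler vector field and the Hamiltonian vector fields of the functions in $\BC[\ov\BO]^H$. Let $J$ be the ideal of functions all of whose iterated derivatives along these fields vanish on $Q_0$. It is the largest stable ideal inside a prime ideal, so it is prime. By the Leibniz rule it is closed under the bracket. It contains the ideal of $Z$, because the fields preserve $Z$. So $J$ defines an irreducible conic coisotropic subvariety $Q$ of $\BO$ with $Q_0\subset Q\subset\Fh^\perp$.

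The Hamiltonian fields of invariant functions are tangent to $Q$. So at a smooth point $\xi$, the map $d\pi$ kills $(T_\xi Q)^\perp\subset T_\xi Q$. The general fibres of $\pi|_Q$ thus have dimension at least $\dim\BO-\dim Q$. Therefore $Q\times_\pi Q$ has a component of dimension at least $\dim\BO$ which dominates $Q$.

After a change of sign in the second factor, this component is a conic Lagrangian in $\BO\times\BO$. It is dominated by a component of its preimage in $T^*\CB\times T^*\CB$ of dimension $\dim\BO+2d=2\dim\CB$, whose closure is a conic Lagrangian. By Lemma~\ref{lm:slice}, $Q$ is the closure of a union of conic Lagrangians. These lie in $\Fh^\perp$, so $Q_0\subset\BO_H$.
\end{proof}

\section{Distinguished Representations}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:series}]
Enumerate the nonzero elements $r_1,r_2,\dots$ of $R$. If the theorem were false, for each $\nu$ there would be a counterexample with $r=r_1\cdots r_\nu$, $C=\nu$ and $m=\nu!$. It is therefore enough to prove the estimates, with $O(\cdot)$ and $\gg$, along a sequence as in Section~\ref{sec:red}. The local system $\CL$ may vary with $\nu$. We may take $\BO$ to be constant. By Lemma~\ref{lm:sys} we may regard $\CZ$ as a finite set of simple systems. By Proposition~\ref{pro:finite}, $n=\dim\BO_{H,\CL}$ is then constant.

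\smallskip
(1) Let $\chi$ be the character of $\rho$, and put
$$f(g)=\sum_{h\in H(k)}\chi(gh).$$
For a function $\psi$ on $G(k)$, let $A_\psi$ be the matrix $\psi(gg'^{-1})$. Then
$$\frac{\dim\rho}{|G(k)||H(k)|}\,A_f$$
is an orthogonal projector of rank $\dim\rho\cdot\dim\rho^{H(k)}$. By Proposition~\ref{pro:known}(1), it suffices to show that $A_f$ has approximate rank $O(q^n)$, and is negligible if $\BO_{H,\CL}$ is empty.

By Proposition~\ref{pro:known}(2) and \eqref{eq:dec}, $f=\sum c_\CG[\CG]$ with moderate coefficients. Each $\CG$ is a basic constituent of a complex $\sum_h\ch_w(gh)$ with $V(\IC_w)=\ov\BO$. This complex is the direct image on $G$ of the complex
$$M(g,b)=\sum_{h\in H}J_w(gh,h^{-1}b)$$
on $G\times\CB$. The pull-back of $M$ to $G\times\TB$ is $K_w(gb,b)$. The maps from $G\times\TB$ to $G\times\CB$ and to $\TB\times\TB$ are smooth and surjective with connected fibres. So each constituent of $M$ pulls back to a shift of $z(gb,b)$ with $z\in\CZ$. By Lemma~\ref{lm:mono}, for each $\CG$ there is a $z\in\CZ$ such that
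$$\SSu(\CG)\subset G\times V(z).$$

Let $e$ be the projector of $\BC[G(k)]$ onto the matrix coefficients of $\rho$. It is an isotypic projector for $G(k)\times G(k)$, attached to a representation of dimension $(\dim\rho)^2\gg q^{\dim\BO}$. We have
$$A_f=eA_f=\sum c_\CG\,eA_{[\CG]},\qquad eA_{[\CG]}=A_{e[\CG]}.$$
There are two cases for each $\CG$.

If $V(z)$ misses $\BO$, then $\SSu(\CG)\subset G\times(\ov\BO\smallsetminus\BO)$. Lemma~\ref{lm:small}, with $\Gamma=G\times G$ and $Y$ a point, shows that $e[\CG]$ is negligible.

If $V(z)$ meets $\BO$, then $\dim V(z)\le n$ by Lemma~\ref{lm:dense} and Proposition~\ref{pro:finite}. Right translations preserve $G\times V(z)$, so the kernel $\CG(gg'^{-1})$ has level at most $n$. By Proposition~\ref{pro:rank}(1), $eA_{[\CG]}$ has approximate rank $O(q^n)$.

The second case cannot occur if $\BO_{H,\CL}$ is empty. This proves (1).

\smallskip
(2) By Proposition~\ref{pro:finite}, there is $z\in\CZ$ with $\dim(V(z)\cap\BO)=n$. Lemma~\ref{lm:slice}, applied to the components of $\SSu(z)$, gives
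$$t(z)\ge n-\tfrac12\dim\BO=\delta.$$

Since $\CL$ labels a series of $G(k)$, its $W$-orbit is stable under Frobenius. So over an extension of bounded degree, $B$ is defined, $T$ is split, $\CL$ comes from a character $\theta$, and the $K_w$ are mixed complexes. Frobenius then permutes the finite set $\CZ$, and a bounded power of it fixes $z$. As $\nu!$ divides $[k':k]$, all this holds over $k'$, and $z$ is basic over $k'$. From now on we write $k$ for $k'$.

The groups $H$ and $T$ are connected, so the equivariance of $z$ passes to its trace function. Thus the columns of $[z]$ are $H(k)$-invariant vectors in the principal series representation $I$ of $\theta$-equivariant functions on $\TB(k)$. It has length at most $|W|$, and its irreducible constituents $\rho$ lie in $\ScE(k,\CL)$. Write
\begin{equation}\label{eq:split}
[z]=\sum_\rho e_\rho[z],\qquad e_\rho[z](b,b')=\frac{\dim\rho}{|G(k)|}\sum_g\chi_\rho(g)\,[z](gb,b').
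\end{equation}

Let $\rho$ have wave front set $\BO'$. By Proposition~\ref{pro:known}(2) and \eqref{eq:ssch}, $e_\rho[z]$ is a moderate combination of the matrices of kernels $\sum_gE(g)z(gb,b')$, where $\SSu(E)\subset G\times\ov{\BO'}$. After the substitution $b=g_1U$, such a kernel becomes the convolution
$$\sum_{g_2}E(g_2g_1^{-1})\,z(g_2U,b').$$
By Lemma~\ref{lm:mono}(2), the moment image of the first projection of its singular support lies in $\ov{\BO'}$. Since $V(z)$ meets $\BO$, the coefficient of $[z]$ in $e_\rho[z]$ is zero unless $\BO\subset\ov{\BO'}$.

Suppose next that $\BO\subset\ov{\BO'}$ and $\BO'\ne\BO$. Then $\dim\rho\gg q^{\dim\BO/2+1}$. The set $C(z)$ lies in $\mu^{-1}(\ov\BO)$, which is $G$-stable of dimension $\dim\CB+\frac12\dim\BO$. So $e_\rho[z]$ is negligible by Lemma~\ref{lm:small}.

Now compare the coefficients of $[z]$ in \eqref{eq:split}. For some $\rho$ with wave front set $\BO$, the coefficient of $[z]$ in $e_\rho[z]$ is not negligible. The columns of this matrix are $H(k)$-invariants in the $\rho$-isotypic part of $I$. Proposition~\ref{pro:rank}(2) gives
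$$|W|\cdot\dim\rho^{H(k)}\ge\rk e_\rho[z]\gg q^{t(z)}\ge q^\delta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After inverting an element of $R$, embed $G$ in a reductive group $G'$ with connected centre and the same derived group. This changes neither $\BO$ nor $\BO_H$. Every irreducible representation of $G(k)$ lies in the restriction of one of $G'(k)$ with the same wave front set, and restriction is a bijection on unipotent representations. So we may assume that the centre is connected.

Part (1) now follows from Theorem~\ref{thm:series}(1) and \eqref{eq:incl}. Part (2) follows from Theorem~\ref{thm:series}(2) and Proposition~\ref{pro:special}. When $\BO_H$ is empty, it only asks that the family exist over $k'$, which holds once $G$ splits. Part (3) is Proposition~\ref{pro:coiso}.
\end{proof}

\begin{ex}
The pair of \cite{Zh13} becomes $(\Sp_{4n},\Sp_{2n}\times\Sp_{2n})$ over $\BC$. An orbit $\BO$ meets $\Fh^\perp$ exactly when every part of its Jordan type has even multiplicity. All such orbits are special, and the intersection is a finite union of Lagrangians by the theorem of Kostant and Rallis. So $\delta=0$ for these orbits, and representations with any other wave front set have no invariants. The distinguished cuspidal unipotent representations of $\Sp_4$ and $\Sp_{12}$ in \cite{Zh13} have wave front sets $(2,2)$ and $(4,4,2,2)$.
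\end{ex}

\begin{ex}
Embed $G$ diagonally in $G^s$, and fix families with special orbits $\BO_1,\dots,\BO_s$. Let $n$ be the largest dimension of a coisotropic subvariety of $\BO_1\times\dots\times\BO_s$ on which $\xi_1+\dots+\xi_s=0$. Over the fields $k'$ of Theorem~\ref{thm:main}, the largest multiplicity of the trivial representation in $\rho_1\otimes\dots\otimes\rho_s$, with $\rho_i$ in the $i$-th family, has order $|k'|^{\,n-\frac12\sum\dim\BO_i}$.
\end{ex}

\begin{ex}\label{ex:torus}
Let $H$ be a maximal torus of $G=\mathrm{PGL}_2$ and let $\BO$ be the regular orbit. Then $\BO_H$ consists of two punctured lines, and $\delta=0$. The Steinberg representation has a two-dimensional space of invariants if $H$ is split, and none otherwise. So a field extension is needed in the lower bounds.
\end{ex}

\end{document}
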